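# General elephants for threefold contractions with one-dimensional fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Reid's general elephant conjecture for all threefold extremal curve germs, with no restriction on the central fibre. Together with Kawakita's theorem, this gives the conjecture for every threefold Mori contraction onto a base of dimension at least two. We also prove it for del Pezzo fibrations near every non-multiple fibre. The main tool is a local inequality on a Gorenstein surface germ. The new arguments use no classification of threefold singularities or contractions.

## 1. Introduction

We work over $\mathbb C$. A threefold *Mori contraction* is a contraction $f:X\to Z$ with $X$ terminal and $\mathbb Q$-factorial, $-K_X$ $f$-ample, and $\rho(X/Z)=1$.

**General elephant conjecture** (Reid [R]; see [P2, Conjecture 3.1]). *Let $f:X\to Z$ be a threefold Mori contraction with $\dim Z>0$, and let $o\in Z$. Over a neighbourhood of $o$, a general member of $|-K_X|$ is a normal surface with Du Val singularities.*

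For one-dimensional fibres the conjecture is studied in a more general analytic form. An *extremal curve germ* is a contraction $f:X\to(Z,o)$ from a terminal threefold such that $-K_X$ is $f$-ample and $C=f^{-1}(o)_{\rm red}$ is a curve. Such a germ is flipping, divisorial, or a $\mathbb Q$-conic bundle.

### Previous results

For extremal curve germs the conjecture was known in the following cases.

- $C$ is irreducible: Mori [M] and Kollár–Mori [KM1] for birational $f$, and Mori–Prokhorov [MP2] for conic bundles.
- $f$ is a $\mathbb Q$-conic bundle and $(Z,o)$ is singular: Mori–Prokhorov [MP1]; see [MP4, Theorem 1.2].
- Each component of $C$ contains at most one point of index greater than $2$: Mori–Prokhorov [MP4, Theorem 1.3]. A rough classification of germs with reducible $C$ is given in [MP5].
- $f$ is a divisorial contraction onto a smooth curve, with an additional hypothesis when $Z$ is not Gorenstein: H.-K. Chen, J.-J. Chen and J. A. Chen [CCC].

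Kawakita [K1, K2] proved the conjecture for Mori contractions of a divisor to a point. For del Pezzo fibrations, Prokhorov proved it when the fibre is reduced, normal and log terminal ([P1]; see [P2, §5]).

### New results

**Theorem A.** *For every extremal curve germ, a general member of $|-K_X|$ is a normal surface with Du Val singularities.*

Conic bundles over a singular base are covered by [MP1]. Every other case follows from the next theorem, which needs only nefness.

**Theorem B.** *Let $f:X\to(Z,o)$ be a projective contraction from a terminal threefold, with $\dim f^{-1}(o)\le1$ and $-K_X$ $f$-nef. Assume that either*

(a) *$f$ is birational, or*

(b) *$Z$ is a smooth surface and $-K_X$ is $f$-big.*

*Then a general $D\in|-K_X|$ is normal with Du Val singularities. So is the surface $S$ in the Stein factorization $D\to S\to Z$.*

For del Pezzo fibrations we remove all hypotheses on the singularities of the fibre. In particular, it may be non-normal.

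**Theorem C.** *Let $f:X\to(Z,o)$ be a contraction from a terminal threefold onto a smooth curve, with $-K_X$ $f$-ample. If the fibre $f^*o$ is reduced and irreducible, then a general member of $|-K_X|$ is normal with Du Val singularities.*

**Corollary D.** *The general elephant conjecture holds if $\dim Z\ge2$. It also holds if $\dim Z=1$ and the fibre over $o$ is not multiple.*

The only case left open is that of multiple fibres of del Pezzo fibrations. Their multiplicity is at most $6$ by [MP3].

### Method

Our argument resembles in outline the one by which Han, Jiang and Luo [HJL] proved Shokurov's conjecture on conic bundles. They retain only the discrepancies of divisors lying over the given point of the base, and transfer this information to a surface. They then conclude by a local inequality between a multiplicity and an intersection number, proved on analytic branches.

Our surface is the elephant itself. In Theorem B, every divisor over $o$ has positive discrepancy; in the notation of [HJL], $\operatorname{mld}(X/Z\ni o)>1$. This bounds from below the intersection number of two elephants and a hyperplane section. An upper bound comes from restricting a reflexive module to the branches of a curve.

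The inequality [HJL, Theorem 1.11] concerns a smooth curve on a smooth surface. Here both are singular, and we prove a different inequality, Proposition 3.1. The count is reminiscent of Chudnovsky's bound for plane curves with assigned multiple points. Resolving the system $|-K_X|$ to study elephants goes back to Alexeev [A].

## 2. Set-up

We work with complex spaces and shrink $Z$ around $o$ without comment. A *contraction* is a projective morphism of normal spaces with $f_*\mathcal O_X=\mathcal O_Z$. Smooth points count as Du Val, and $D$ is allowed to be empty. Terminal threefold singularities are isolated and rational, hence Cohen–Macaulay [KM2].

Put
$$V=\bigl(f_*\mathcal O_X(-K_X)\bigr)_o ,$$
and fix any finite-dimensional $\mathbb C$-subspace $V_0\subset V$ that generates $V$ over $\mathcal O_{Z,o}$. Write $D_s$ for the divisor of a nonzero $s\in V$. A *general member* of $|-K_X|$ is $D_s$ for general $s\in V_0$. If $f$ is algebraic, then $V_0$ may be chosen to consist of algebraic sections, so the algebraic statements follow from the analytic ones.

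Suppose that $V_0\neq0$ and that its linear system has no fixed component. Let $p:W\to X$ be a projective resolution on which the map defined by $V_0$ is a morphism. Write
$$K_W=p^*K_X+G,\qquad p^*D_s=T_s+R. \tag{2.1}$$
Here $R$ is a fixed $p$-exceptional $\mathbb Q$-divisor, and the $T_s$ with $s\in V_0$ form a base-point-free system. Since $V_0$ generates $V$, the divisor $T_s$ is effective for every nonzero $s\in V$. Since $X$ is terminal, every $p$-exceptional prime divisor has positive coefficient in $G$.

Fix a general $s\in V_0$, and put $D=D_s$ and $T=T_s$. By Bertini's theorem, $T$ is smooth and is the strict transform of $D$. In particular, $D$ is reduced. The meromorphic $3$-form $1/s$ has divisor $G-R-T$ on $W$. Its residue along $T$ is a meromorphic $2$-form $\omega$ with
$$\operatorname{div}_T(\omega)=(G-R)|_T. \tag{2.2}$$

**Lemma 2.1.** *If $\omega$ is holomorphic on $T$, then $D$ is normal with Du Val singularities.*

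*Proof.* Consider the exact sequence
$$0\to\omega_X\xrightarrow{\ s\ }\mathcal O_X\to\mathcal O_D\to0. \tag{2.3}$$
It shows that $D$ is Cohen–Macaulay. Applying $\mathcal Hom(-,\omega_X)$ shows that $\omega_D$ is freely generated by the residue $\omega$ of $1/s$.

Let $q:T\to D$ be the induced resolution. We have $q_*\omega_T\subset\omega_D$. If $\omega$ is holomorphic, it follows that
$$(q_*\mathcal O_T)\,\omega\subset\mathcal O_D\,\omega .$$
Hence $q_*\mathcal O_T=\mathcal O_D$, and $D$ is normal. A generator of $\omega_D$ is holomorphic on a resolution, so $D$ has canonical, that is Du Val, singularities. ∎

## 3. A criterion for Du Val singularities

In this section $(S,x)$ is a normal Gorenstein surface germ with maximal ideal $\mathfrak m$, and $L$ is a reflexive $\mathcal O_{S,x}$-module of rank one. A nonzero $\sigma\in L$ defines an effective Weil divisor $\Gamma_\sigma$.

For a resolution $\mu:T\to S$, let $\mu^*\Gamma_\sigma$ be the numerical pullback. This is the $\mathbb Q$-divisor that pushes forward to $\Gamma_\sigma$ and has degree zero on every exceptional curve. Let $K_{T/S}$ be the divisor on $T$ of a generator of $\omega_S$. Intersection numbers of curve germs without common components are sums of local intersection numbers over $x$.

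Suppose that $\mathfrak m\mathcal O_T=\mathcal O_T(-M)$ is invertible. Let $g$ be a general linear combination of generators of $\mathfrak m$, and let $A=\{g=0\}\subset S$. Then
$$\mu^*A=\tilde A+M,$$
where $\tilde A$ is smooth and has no exceptional component. The curve $A$ is Gorenstein and generically reduced, hence reduced, and $\tilde A\to A$ is its normalization.

Write $\mathcal O=\mathcal O_{A,x}$, let $\bar{\mathcal O}$ be its normalization, and let $\mathfrak c$ be the conductor. The delta invariant and the multiplicity of $A$ are
$$\delta=\dim\bar{\mathcal O}/\mathcal O,\qquad e=\dim\bar{\mathcal O}/\mathfrak m\bar{\mathcal O}=\tilde A\cdot M .$$
Since $A$ is Gorenstein, we have [S, Chapter IV]
$$\dim\mathcal O/\mathfrak c=\delta,\qquad \dim\bar{\mathcal O}/\mathfrak c=2\delta, \tag{3.1}$$
and the divisor on $\tilde A$ of a generator of $\omega_A$ is minus the conductor divisor.

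**Proposition 3.1.** *There is a nonzero $\sigma\in L$ such that $\Gamma=\Gamma_\sigma$ has no component in common with $A$, and*
$$(A\cdot\Gamma)_x\le\delta,\qquad \tilde A\cdot(K_{T/S}+\mu^*\Gamma)\le e-\delta .$$

*Proof.* Let $\eta$ generate $\omega_S$. The residue of $\eta/g$ generates $\omega_A$. The divisor of $\eta/g$ on $T$ is $K_{T/S}-M-\tilde A$, so its residue has divisor $(K_{T/S}-M)|_{\tilde A}$ on $\tilde A$. Taking degrees and using (3.1) gives
$$\tilde A\cdot K_{T/S}=e-2\delta. \tag{3.2}$$

The module $L$ has depth $2$ and is invertible away from $x$. Hence $I=L/gL$ is a torsion-free $\mathcal O$-module of rank one on every branch of $A$. Regard $I$ as a fractional ideal. A general linear combination $\bar\sigma$ of its generators has, on every branch, the least order attained by $I$. Therefore
$$\bar\sigma\,\mathcal O\subset I\subset\bar\sigma\,\bar{\mathcal O},$$
and so $\dim I/\bar\sigma\mathcal O\le\delta$.

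Lift $\bar\sigma$ to $\sigma\in L$, and put $\Gamma=\Gamma_\sigma$. It contains no branch of $A$. The module $P=L/\sigma\mathcal O_S$ is zero or Cohen–Macaulay of dimension one, and its associated cycle is $\Gamma$. Thus
$$(A\cdot\Gamma)_x=\dim P/gP=\dim I/\bar\sigma\mathcal O\le\delta. \tag{3.3}$$
By the projection formula and the equality $M\cdot\mu^*\Gamma=0$, we have $(A\cdot\Gamma)_x=\tilde A\cdot\mu^*\Gamma$. Adding (3.2) and (3.3) finishes the proof. ∎

**Theorem 3.2.** *Let $\mu:T\to S$ be any resolution. Suppose that, for every nonzero $\sigma\in L$, every exceptional curve has strictly positive coefficient in $K_{T/S}+\mu^*\Gamma_\sigma$. Then $(S,x)$ is Du Val.*

*Proof.* Blowing up a point of $T$ over $x$ replaces the effective divisor $K_{T/S}+\mu^*\Gamma_\sigma$ by its pullback plus the new exceptional curve. This preserves the hypothesis, so we may assume that $\mathfrak m\mathcal O_T$ is invertible.

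Take $A$ and $\Gamma$ as in Proposition 3.1. Since $\tilde A$ meets the exceptional locus,
$$0<\tilde A\cdot(K_{T/S}+\mu^*\Gamma)\le e-\delta .$$
So $\delta\le e-1$. On the other hand, $\mathcal O$ is contained in $\mathbb C+\mathfrak m\bar{\mathcal O}$, which has codimension $e-1$ in $\bar{\mathcal O}$. Hence
$$\mathcal O=\mathbb C+\mathfrak m\bar{\mathcal O}.$$
The maximal ideal of $\mathcal O$ is therefore an ideal of $\bar{\mathcal O}$, so it lies in $\mathfrak c$. By (3.1), $\delta\le1$. Consequently
$$(A\cdot\Gamma)_x\le1. \tag{3.4}$$

Let $\nu:T_0\to S$ be the minimal resolution, and suppose that $S$ is not Du Val. Then $K_{T_0/S}$ is a nonzero, integral, $\nu$-nef exceptional divisor. By the negativity lemma and the connectedness of the exceptional locus, each exceptional curve has coefficient at most $-1$ in it.

Since $T$ dominates $T_0$, the hypothesis now shows that each exceptional curve has coefficient greater than $1$ in $\nu^*\Gamma$. The strict transform $A_0$ of $A$ meets one of these curves. Thus
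$$(A\cdot\Gamma)_x=A_0\cdot\nu^*\Gamma>1,$$
contradicting (3.4). ∎

## 4. Proof of Theorems A and B

Assume the hypotheses of Theorem B, and put $C=f^{-1}(o)_{\rm red}$. We may assume that $X\setminus C$ is smooth and that all fibres have dimension at most one.

Relative Kawamata–Viehweg vanishing (see [N] for the analytic version) gives
$$R^if_*\mathcal O_X=0\qquad(i>0). \tag{4.1}$$
In case (a) it follows that $Z$ has rational singularities, so $\mathcal O_Z$ and $\omega_Z$ have depth $3$. By duality, (4.1) also gives
$$
\begin{aligned}
&f_*\omega_X\cong\omega_Z,\quad R^1f_*\omega_X=0&&\text{in case (a)},\\
&f_*\omega_X=0,\quad R^1f_*\omega_X\cong\omega_Z&&\text{in case (b)}.
\end{aligned}\tag{4.2}
$$

**Step 1. The base locus of $V_0$ is contained in $C$.**

Let $z\ne o$. Since $V_0$ generates $f_*\mathcal O_X(-K_X)$ near $o$, it suffices to show that the line bundle $\mathcal O_X(-K_X)$ is globally generated near $f^{-1}(z)$. This is clear if the fibre is a point.

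Otherwise, by (4.1) and the exponential sequence, a line bundle on the germ of $X$ along $f^{-1}(z)$ is determined by its degrees on the components of the fibre. For each component $B$, choose $-K_X\cdot B\ge0$ general points of $B$, and a smooth surface germ transverse to $B$ at each of them. The sum of all these germs is a member of $|-K_X|$ near the fibre. Two disjoint choices of points give two disjoint members, which proves the claim.

Since $C$ has codimension at least two, §2 applies. Choose $p$ to be an isomorphism over $X\setminus C$, with $p^{-1}(C)$ a divisor. Every component of $p^{-1}(C)$ is $p$-exceptional, so
$$\operatorname{Supp}G=p^{-1}(C). \tag{4.3}$$
Take $s,D,T,\omega$ as in §2. We may assume that $D$ meets $C$, since otherwise $D$ is empty over a neighbourhood of $o$. Let $S=\operatorname{Specan}f_*\mathcal O_D$, which is finite over $Z$.

**Step 2. $S$ is a normal Gorenstein surface.**

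Pushing forward (2.3) and using (4.2), we get exact sequences
$$
\begin{aligned}
&0\to\omega_Z\to\mathcal O_Z\to f_*\mathcal O_D\to0&&\text{in case (a)},\\
&0\to\mathcal O_Z\to f_*\mathcal O_D\to\omega_Z\to0&&\text{in case (b)}.
\end{aligned}\tag{4.4}
$$
In both cases $f_*\mathcal O_D$ has depth at least $2$. As $\dim S\le2$, the space $S$ is Cohen–Macaulay of pure dimension two.

Over $Z\setminus\{o\}$, the space $S$ is the Stein factorization of the smooth surface $D\setminus C$, so it is normal there. By Serre's criterion, $S$ is normal. The induced map $\mu:T\to S$ is proper and has connected general fibres. Both spaces have pure dimension two, so $\mu$ is a resolution.

The divisor (2.2) is supported in $T\cap p^{-1}(C)$, which $\mu$ maps to a finite set. Hence $\omega$ generates $\omega_S$. So $S$ is Gorenstein, and
$$K_{T/S}=(G-R)|_T. \tag{4.5}$$

**Step 3. The other elephants form a reflexive module on $S$.**

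The sheaf $\mathcal Q=\mathcal O_X(-K_X)/s\mathcal O_X$ is an $\mathcal O_D$-module, invertible on $D\setminus C$. Its direct image $\mathcal L$ on $S$ is coherent of rank one. By (4.1),
$$\bigoplus_{x\mapsto o}\mathcal L_x=(f_*\mathcal Q)_o=V/s\mathcal O_{Z,o}. \tag{4.6}$$

Sections of the reflexive sheaf $\mathcal O_X(-K_X)$ extend uniquely across $C$, which has codimension at least two. So sections of $f_*\mathcal O_X(-K_X)$ extend uniquely across $o$. That is, $\operatorname{depth}V\ge2$.

In case (a), the depth lemma gives
$$\operatorname{depth}(V/s\mathcal O_{Z,o})\ge\min\{\operatorname{depth}V,\ \operatorname{depth}\mathcal O_{Z,o}-1\}=2 .$$
In case (b), $\mathcal O_{Z,o}$ is regular of dimension two, so $V$ is free. The general element $s$ is part of a basis, so $V/s\mathcal O_{Z,o}$ is free as well.

In both cases each $\mathcal L_x$ has depth two. It is therefore a reflexive $\mathcal O_{S,x}$-module.

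**Step 4. The criterion applies.**

Fix $x\in S$ over $o$, and work over the germ $(S,x)$. Let $\sigma\in\mathcal L_x$ be nonzero. By (4.6), it is the image of some $s'\in V$. Put
$$N=(p^*D_{s'})|_T=T_{s'}|_T+R|_T .$$
The restriction $T_{s'}|_T$ is a well-defined effective divisor because $\sigma\neq0$. We have $\mu_*N=\Gamma_\sigma$, and $N$ is $\mu$-nef because $-K_X$ is $f$-nef.

Thus $N-\mu^*\Gamma_\sigma$ is exceptional and $\mu$-nef. The negativity lemma gives
$$\mu^*\Gamma_\sigma\ge N\ge R|_T .$$
Together with (4.5), this yields
$$K_{T/S}+\mu^*\Gamma_\sigma\ge G|_T .$$
Every exceptional curve over $x$ lies in $p^{-1}(C)$, so by (4.3) it has positive coefficient in $G|_T$. By Theorem 3.2, $(S,x)$ is Du Val.

It follows that $K_{T/S}\ge0$, so $\omega$ is holomorphic on $T$. Lemma 2.1 completes the proof of Theorem B. ∎

An extremal curve germ is birational, a conic bundle over a smooth base, or a conic bundle over a singular base. Theorem B covers the first two cases and [MP1] covers the third. This proves Theorem A. ∎

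## 5. Proof of Theorem C

Let $t$ be a local parameter at $o$, and let $F=f^*o$. We may assume that $f$ is smooth over $Z\setminus\{o\}$. Its fibres $X_z$ there are del Pezzo surfaces of some degree $d\geq1$.

The module $V$ is free of rank $d+1$, and $V_0$ maps onto $H^0(X_z,-K_{X_z})$ for $z\neq o$. Since $F$ is reduced and irreducible, the sections vanishing along $F$ are exactly those in $tV$. In particular, $F$ is not a fixed component.

If $d\ge2$, there are no base points outside $F$. If $d=1$, the base scheme outside $F$ is a section of $f$. Choose $p$ as in §2 so that $p^{-1}(F)$ is a simple normal crossing divisor. Over $X\setminus F$, take $p$ to be an isomorphism if $d\ge2$, and the blow-up of the base section if $d=1$.

When $d=1$, the horizontal exceptional divisor has coefficient $1$ in both $G$ and $R$. So in all cases $T\to Z$ is a genus one fibration, and $\operatorname{div}_T(\omega)$ is supported in its central fibre $\Phi$.

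Choose another general $s'\in V_0$, and put
$$H=T_{s'}|_T,\qquad N=(p^*D_{s'})|_T .$$
Both divisors are nef over $Z$, and $N\cdot\Phi=d$. By (2.1) and (2.2),
$$N=H+G|_T-\operatorname{div}_T(\omega). \tag{5.1}$$

**Step 1. Counting sections on the fibre.**

Let $F_W$ be the strict transform of $F$. By Bertini's theorem, $T\cap F_W$ is a disjoint union of smooth curves $C_1,\dots,C_k$, none contained in a $p$-exceptional divisor. Each $C_i$ has coefficient $1$ in $\Phi$, and coefficient $0$ in both $G|_T$ and $\operatorname{div}_T(\omega)$. Every other component of $\Phi$ lies in a $p$-exceptional divisor, so it has positive coefficient in $G|_T$.

The image of $V_0$ in $H^0(F_W,\mathcal O(T))$ is isomorphic to $V/tV$, which has dimension $d+1$. Restriction from $F_W$ to $T\cap F_W$ has a one-dimensional kernel. Hence $k\ge1$, and
$$d\le\sum_i h^0\bigl(C_i,\mathcal O_{C_i}(H)\bigr)\le\sum_i(1+H\cdot C_i). \tag{5.2}$$

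**Step 2. Passing to the minimal model.**

Let $T\to T_0$ be the relatively minimal model over $Z$, with central fibre $\Phi_0$. The divisor of $\omega$ on $T_0$ is supported in $\Phi_0$. It has degree zero on every component, because $T_0\to Z$ is a relatively minimal genus one fibration. By Zariski's lemma it equals $c\Phi_0$ for some $c\in\mathbb Q$. Thus
$$\operatorname{div}_T(\omega)=c\Phi+K_{T/T_0}.$$

Let $a_i\ge0$ be the coefficient of $C_i$ in $K_{T/T_0}$. Comparing coefficients gives $a_i=-c$ for all $i$. If $c=0$, then $\omega$ is holomorphic, and Lemma 2.1 finishes the proof.

**Step 3. The case $c<0$ is impossible.**

Suppose that $c<0$. Then all the $C_i$ are exceptional over $T_0$, with the same discrepancy. Starting from $T$, successively contract $(-1)$-curves that are exceptional over $T_0$ and are not images of any $C_i$. We reach a factorization
$$T\xrightarrow{\ \pi\ }\hat T\to T_0$$
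in which every $(-1)$-curve of $\hat T$ exceptional over $T_0$ is one of the curves $\hat C_i=\pi(C_i)$.

We claim that every $\hat C_i$ is a $(-1)$-curve. Factor $\hat T\to T_0$ into point blow-ups. If a point of this curve were blown up after the curve appeared, some $(-1)$-curve $\hat C_j$ would lie over that point. Then $a_j>a_i$, a contradiction. Moreover, the $\hat C_i$ are pairwise disjoint, since the intersection form on exceptional curves is negative definite.

Let $\hat N,\hat H,\hat G,\hat\Phi$ be the pushforwards of $N,H,G|_T,\Phi$. By the projection formula, $\hat N$ is nef over $Z$, $\hat N\cdot\hat\Phi=d$, and
$$\hat H\cdot\hat C_i=H\cdot\pi^*\hat C_i\ge H\cdot C_i .$$

Each $\hat C_i$ meets another component of $\hat\Phi$. That component is not one of the $\hat C_j$, so it has positive coefficient in $\hat G$. Since $\hat G$ is effective and does not contain $\hat C_i$, we get $\hat G\cdot\hat C_i>0$. Now (5.1) gives
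$$\hat N\cdot\hat C_i=\hat H\cdot\hat C_i+\hat G\cdot\hat C_i-K_{\hat T}\cdot\hat C_i>H\cdot C_i+1 .$$
Summing over $i$ and using (5.2), we obtain
$$d=\hat N\cdot\hat\Phi\ge\sum_i\hat N\cdot\hat C_i>\sum_i(1+H\cdot C_i)\ge d .$$
This contradiction proves Theorem C. ∎

For a multiple fibre, $V/tV$ need not inject into the sections on the reduced fibre, and this count does not suffice.

## 6. Consequences and sharpness

*Proof of Corollary D.* Let $f$ be a Mori contraction with $\dim Z\ge2$. Either $f$ is birational and contracts a divisor to $o$, or $\dim f^{-1}(o)\le1$. The first case is Kawakita's theorem [K1, K2]; see [P2, §4]. The second is Theorem A if the fibre is a curve, and Theorem B(a) if it is a point.

If $\dim Z=1$, every fibre is irreducible, because $X$ is $\mathbb Q$-factorial and $\rho(X/Z)=1$. So Theorem C applies to every non-multiple fibre. ∎

**Corollary E.** *Let $f:X\to Z$ be a Mori contraction of a divisor $E$ onto a curve $\Lambda$, and suppose that $Z$ is Gorenstein at $o\in\Lambda$. Then a general hypersurface of $(Z,o)$ containing $\Lambda$ has a Du Val singularity at $o$, however singular $\Lambda$ may be.*

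*Proof.* Over the general point of $\Lambda$, the map $f$ is the blow-up of $\Lambda$. Hence $K_X=f^*K_Z+E$, and trivializing $\omega_Z$ identifies $V$ with the ideal of $\Lambda$. By (4.4), $S$ is the hypersurface $\{s=0\}$. Now apply Theorem B(a). ∎

In particular, the general elephant hypothesis in Ducat's study [D] of extractions from singular curves in smooth threefolds always holds.

**Example.** In Theorem B, "terminal" cannot be replaced by "canonical". Let $X=Z$ be the isolated canonical quotient singularity $\frac19(1,4,7)$, with coordinates $x,y,z$ on its smooth cover. Sections of $-K_X$ are the semi-invariants of weight $3$ modulo $9$. The monomials of least degree among these are $x^3,y^3,z^3,xyz$. A general elephant is therefore the quotient of a simple elliptic singularity by a group acting freely away from the origin, so it is not Du Val.
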